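# Testing acyclicity with two-way access, and tight adaptive bounds for dense graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that for every δ > 0 there is an ε > 0 such that ε-testing acyclicity of bounded-degree digraphs requires $n^{1-\delta}$ queries, even with two-sided error and access to both outgoing and incoming arcs. The previous bound in this model was $\Omega(n^{1/3})$.

We also prove a general theorem that lifts bounded-degree lower bounds to the adjacency-matrix model. It shows that the adaptive query complexity in the dense model is $\varepsilon^{-2+o(1)}$ for acyclicity, and $\Theta(\varepsilon^{-2})$ for colourability with any fixed number κ ≥ 3 of colours.

## 1. Introduction

Let $\mathrm{fas}(G)$ be the least number of arcs whose deletion makes the digraph $G$ acyclic. Bender and Ron [BR02] introduced acyclicity testing in two settings.

* **Bounded degree.** An $n$-vertex digraph with degree bound $d$ is ε-far from acyclic if $\mathrm{fas}(G)\ge\varepsilon dn$. In the *bidirectional* model, a *neighbourhood query* returns all in- and out-neighbours of a vertex. In the weaker *unidirectional* model, only out-neighbours are returned.
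* **Dense.** A *pair query* returns the arcs between two vertices. An $M$-vertex graph is ε-far from a property if at least $\varepsilon M^2$ changes are needed to obtain it. Query complexity is the worst case over $M$.

Unless stated otherwise, testers are adaptive and have two-sided error at most 1/3.

### Previous results

In the bidirectional model, the best lower bounds we know of are $\Omega(n^{1/3})$ [BR02] and, for one-sided error, $\Omega(\sqrt n)$ (see [CPW26, §1.2]). Determining the complexity is Problem 41 of the sublinear.info list, posed by Ron.

More is known in the unidirectional model. Chen, Randolph, Servedio and Sun [CRSS20] proved a one-sided bound of $\tilde\Omega(n^{5/9})$; see also [Yos26]. Czumaj, Peng and Wang [CPW26] recently proved a two-sided bound of $\Omega(n^{1-\delta})$, with ε depending on δ. Their construction depends on one-way access. No arc enters its cyclic core, so a tester that follows incoming arcs stays inside the core.

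In the dense model, acyclicity is testable with $\tilde O(\varepsilon^{-2})$ queries [BR02]. For fixed κ, κ-colourability is testable with $\tilde O(\varepsilon^{-2})$ queries [Soh12, BS23], and Xu [Xu26] removed the logarithmic factors. Bogdanov and Trevisan [BT04] proved an adaptive $\Omega(\varepsilon^{-3/2})$ bound for bipartiteness. We know of no larger adaptive bound for acyclicity or κ-colourability. Blais and Seth [BS23] list as open whether the quadratic bound for κ-colourability can be beaten.

### New results

**Theorem 1.** For every δ > 0 there is an $\varepsilon_0>0$ such that, for all large $n$, there are distributions $\mathcal Y$ and $\mathcal N$ on simple $n$-vertex digraphs of in- and out-degree at most 2 with these properties:

* Every graph in $\mathcal Y$ is acyclic.
* Every graph in $\mathcal N$ has $\mathrm{fas}\ge\varepsilon_0 n$.
* Every algorithm making at most $n^{1-\delta}$ bidirectional neighbourhood queries distinguishes them with advantage $o(1)$.

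For a graph or digraph $G$ on $[n]$, the *random blow-up* $B_M(G)$ has vertex set $[M]$. Each $x\in[M]$ receives an independent uniform *type* $\tau_x\in[n]$, and $x\to y$ is an arc exactly when $\tau_x\to\tau_y$ is an arc of $G$.

**Theorem 2 (lifting).** Let $G$ be loopless, with at most Δ neighbours per vertex, where $1\le\Delta\le n/4$. Any algorithm making $Q$ pair queries to $B_M(G)$ can be simulated exactly in distribution with $O(\Delta Q/n)$ expected neighbourhood queries to $G$. The simulator is given only $n$, Δ, $M$ and the oracle.

**Theorem 3.** In the dense model:

(a) testing acyclicity requires $\Omega_\delta(\varepsilon^{-2+\delta})$ queries, for every δ > 0;

(b) testing κ-colourability requires $\Omega_\kappa(\varepsilon^{-2})$ queries, for every κ ≥ 3.

Thus the Bender–Ron tester has the optimal exponent, and (b) matches [Xu26] up to a constant factor. We do not decide whether bounded-degree acyclicity has an $o(n)$-query tester for each fixed ε.

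### Ideas and credit

We adapt two ideas from the matching lower bound of Azarmehr, Behnezhad, Roghani and Rubinstein [ABRR25].

The first, which goes back to [BRR24], is to hide an instance recursively among edges of much larger degree, so that the algorithm loses a polynomial factor at each level. We nest Bender–Ron layered graphs in this way. The sources and sinks of each inner graph are wired into the next level, so degrees reveal nothing about them in either direction.

The second is the *pseudo edge*: a sparse random superset of the informative queries, chosen independently of the hidden labels. In Theorem 2, the simulator marks pseudo edges without looking at $G$, and tests only those pairs for adjacency.

The proof in [CPW26] also uses a hierarchy, high-girth cores and counts of injective embeddings. Our Lemma 4 is closely related to their counting argument. Our local sampler is in the spirit of [AJ22, LWY25] and uses a standard Bernoulli-factory series [NP05].

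## 2. The construction

Distances and girth ignore arc directions.

### 2.1 Parameters

Fix an integer $H\ge6$ with $(H-3)/(H+9)>1-\delta$. Define constants
$$c=3H(H+9),\qquad A=(5c+4)H(H+9),\qquad d_0=51,\qquad d_h=d_{h-1}^{\,400Ac}\quad(1\le h\le H).$$
Let $b$ be a large multiple of $d_H$. In Sections 2–4, asymptotics refer to $b\to\infty$, and implicit constants depend only on $H$. Put
$$k=b^H,\qquad \lambda=k/b^3,\qquad U=k^{H+9}.$$
Then $U^3=b^c$ and $U^{5c+4}=b^A$. Define
$$\ell_h=1+\left\lceil \frac{2A\ln b}{\ln d_h}\right\rceil,\qquad r_H=0,\qquad r_{h-1}=r_h+\ell_h .$$
Summing a geometric series gives $r_h\le 2H+\ln b/(100c\ln d_h)$. Hence, for large $b$,
$$(2d_h)^{r_h+2}\le b^{1/(40c)}\qquad(0\le h\le H).\tag{1}$$

### 2.2 Two cores

We use the following case of the theorem of Lubotzky, Phillips and Sarnak [LPS88]. For every large prime $q\equiv1\pmod{404}$, there is a 102-regular graph $X$ on $q(q^2-1)/2$ vertices with girth at least $2\log_{101}q$ and second eigenvalue at most $2\sqrt{101}$.

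By the prime number theorem for progressions, we may choose $q\in[b^{1/3},2b^{1/3}]$. Orient $X$ along an Euler tour, so that all in- and out-degrees are 51. Put
$$R=c(2r_0+1),\qquad L=2R+2.$$
By (1), the girth of $X$ exceeds $2R+1$.

Let $X[m]$ have vertex set $V(X)\times[m]$, with an arc $(v,i)\to(w,i+1)$ whenever $v\to w$ in $X$ and $i<m$. It is acyclic. Its projection to $X$ is locally injective, so its girth also exceeds $2R+1$. Define
$$K^0=X[2L],\qquad K^1=X[L]\ \sqcup\ (L\text{ disjoint copies of }X).$$
Both have $2L|X|$ vertices. Colour each vertex as a source, a sink, or ordinary.

The *pattern* of a vertex tuple $(x_1,\dots,x_a)$ is the coloured digraph, with marks $x_1,\dots,x_a$, consisting of:

* the vertices within distance $r_0$ of the marks;
* the arcs with an endpoint at distance less than $r_0$ from the marks.

**Lemma 4.** For $a\le c$, the isomorphism type of the pattern of $a$ independent uniform vertices has the same law in $K^0$ and $K^1$.

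*Proof.* All homomorphisms here preserve colours.

A radius-$R$ ball in either core is a tree. It is determined by the distance from its centre to the sources or to the sinks, if that distance is at most $R$. No vertex is within distance $R$ of both. For each $0\le j\le R$, each core has $|X|$ vertices at distance $j$ from the sources and $|X|$ at distance $j$ from the sinks. All other vertices have the same ball.

So the two cores have the same multiset of rooted, coloured radius-$R$ balls. Summing over the image of one vertex gives $\hom(F,K^0)=\hom(F,K^1)$ for every connected $F$ of diameter at most $R$.

Let $J$ be a pattern. In any quotient of $J$, each component is covered by at most $c$ balls of radius $r_0$, and so has diameter at most $R$. Homomorphism counts multiply over components. By Möbius inversion over partitions, the number $\mathrm{inj}(J,K)$ of injective homomorphisms is a fixed linear combination of homomorphism counts of quotients of $J$. Therefore $\mathrm{inj}(J,K^0)=\mathrm{inj}(J,K^1)$.

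Vertices of $J$ at distance less than $r_0$ from the marks have the full degree for their colour. Hence an injective homomorphism maps $J$ onto the pattern of the images of its marks. Exactly $\mathrm{inj}(J,K)/|\mathrm{Aut}(J)|$ tuples therefore have pattern $J$, where automorphisms fix the marks. ∎

### 2.3 The hierarchy

We define random directed multigraphs $G_0,\dots,G_H$. Each vertex of $G_h$ has $d_h$ *in-stubs* and $d_h$ *out-stubs*.

A *junction* consists of a set of out-stubs and an equally large set of in-stubs. They are joined into arcs by a uniformly random bijection, independently for each junction. A stub in no junction is *dangling*.

The graph $G_h$ will have $n_h$ vertices, $f_h$ dangling in-stubs and $f_h$ dangling out-stubs.

**Level 0.** A *block* with bit $\sigma\in\{0,1\}$ is a random lift of $K^\sigma$. Each vertex is replaced by a fibre of $k^4$ vertices. Each arc is replaced by a junction that uses one stub from every vertex in the two fibres. The in-stubs over sources and the out-stubs over sinks dangle.

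Let $G_0$ be the disjoint union of $k^3$ blocks. Whatever their bits are,
$$n_0=2L|X|k^7\in[k^7,k^8],\qquad f_0=51|X|k^7.$$

**Level $h\ge1$.** Put $f_h=f_{h-1}+(d_h-d_{h-1})n_{h-1}$. The graph $G_h$ has $3k$ layers.

* Each *middle layer*, numbered $k+1,\dots,2k$, is an independent copy of $G_{h-1}$. We call its stubs *old* and its arcs *inner*. Each of its vertices receives $d_h-d_{h-1}$ new in-stubs and as many new out-stubs.
* Every other layer is *plain*. It has $f_h/d_h$ vertices and no internal arcs.

Every layer now has $f_h$ unmatched stubs in each direction. For each $i<3k$, a *level-$h$ junction* joins the unmatched out-stubs of layer $i$ to the unmatched in-stubs of layer $i+1$. Only the in-stubs of layer 1 and the out-stubs of layer $3k$ remain dangling.

By induction, $k$ divides $n_h$ and $f_h$, so all layer sizes are integers. Also,
$$\tfrac12d_hn_{h-1}\le f_h\le d_hn_{h-1},\qquad kn_{h-1}\le n_h\le3kn_{h-1},\qquad 2d_Hn_H<U.\tag{2}$$

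Write $G_h^\sigma$ when the bits of all the blocks are given by the vector σ. Different middle layers may have different bits.

**Lemma 5.** The graph $G_H^{\mathbf 0}$ is acyclic. With probability $1-o(1)$, $\mathrm{fas}(G_H^{\mathbf 1})\ge3^{-H}n_H$.

*Proof.* The first statement follows by induction, since level-$h$ arcs increase the layer number.

For the second, consider the lift of one copy of $X$. It has $m=k^4|X|$ vertices. Fix a set $S$ of half of them, and let $x_v$ be the fraction of fibre $v$ lying in $S$. Let $A_X$ be the undirected adjacency matrix of $X$. The expected number of arcs leaving $S$ is
$$k^4\sum_{v\to w}x_v(1-x_w)=k^4\left(\frac{51|X|}2-\frac{x^{\top}A_Xx}2\right)\ge m\left(\frac{51}2-\frac{102+2\sqrt{101}}8\right)\ge10m .$$
This number is a sum of independent hypergeometric variables, so the Chernoff bound applies to it [Hoe63]. It is below $5m$ with probability at most $e^{-10m/8}$.

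Take a union bound over the at most $2^m$ sets $S$ and the at most $U$ lifts. With probability $1-o(1)$, every ordering of every such lift has at least $5m$ arcs from its second half to its first. These lifts are disjoint and contain $k^Hn_0/2\ge3^{-H}n_H/2$ vertices in total. ∎

## 3. Indistinguishability

### 3.1 An exploration game

At each vertex of $G_h$, number the in-stubs uniformly at random by $[d_h]$, and do the same independently for the out-stubs. A *port* is a direction together with a number. Vertices are named in order of first appearance.

A *probe* specifies a port of a vertex already seen. The answer is either "dangling" or the name and port at the other end of the arc. We may assume that no probe is made whose answer is already known.

Set
$$s_h=\lambda^{h+2},\qquad T_0=0,\qquad T_h=\lambda^h\quad(h\ge1).$$
The game on $G_h$ has two phases.

1. Draw $s_h$ independent uniform vertices, called *seeds*. In breadth-first order from the set of seeds, probe every port of every vertex at distance less than $r_h$.
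2. The player makes at most $T_h$ further adaptive probes.

The player's *view* consists of its coins, the names of the seeds, and all answers.

A junction is *sparse* if, on each side, at most a $1/k$ fraction of its stubs belong to seen vertices. By (1), at most $bs_h+T_h\le k^{h+3}$ vertices are ever seen. Consequently,
$$\text{in the game on }G_h\text{, the level-}h\text{ junctions are always sparse.}\tag{3}$$
For $h=0$, this holds because each side of a junction has one stub at each of $k^4$ vertices. For $h\ge1$, it holds because $f_h\ge d_hk^{h+6}/2$.

**Proposition 6.** For $0\le h\le H$ and every player on $G_h$:

(a) For every σ, all junctions of all levels are sparse at the end, except with probability $O(k^hU^{-3})$.

(b) If σ and σ′ differ in one block, the two views have total variation distance $O(k^hU^{-3})$.

We prove this by induction on $h$.

### 3.2 The base case

Part (a) is (3).

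For (b), the differing block receives more than $c$ seeds with probability at most $(s_0/k^3)^c\le k^{-c}\le U^{-3}$. Condition on which block each seed falls in, and suppose this block receives at most $c$.

The projections of its seeds to the core are independent and uniform. Given their pattern $J$, the search in this block explores a random lift of $J$, with random ports, from uniform points in the marked fibres. Its law depends only on the isomorphism type of $J$. Lemma 4 now gives identical views, since $T_0=0$.

### 3.3 The inductive step

Fix $h\ge1$ and a player $P$. By averaging, we may assume $P$ is deterministic. Write $T=T_h$ and $\ell=\ell_h$, and set
$$(t,u)=(c,1)\ \text{ if }h=1,\qquad\qquad t=u=bT/k\ \text{ if }h\ge2.$$
In both cases $T/k\le t\le cu$. If $h\ge2$, then $t\ge b$.

We use the following terms for Phase 2.

* A probe is *fresh* if it discovers a new vertex. It is a *collision* if it returns a seen vertex.
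* A *chain* is a sequence of ℓ fresh probes in which each probe after the first is made at the vertex discovered by its predecessor. The probes need not be consecutive in time.
* A chain is *inner* if all its arcs are inner. Chains are *disjoint* if they share no probe.
* Time $j$ is *calm* if the first $j$ probes do not contain $u$ disjoint inner chains.

The calm times form an initial interval containing 0. We first show that, during this interval, the exploration of each middle layer can be carried out within the game on $G_{h-1}$.

#### The induced players

For a middle layer $i$, define a player $P_i$ on $G_{h-1}$. It treats its input as layer $i$ and simulates both phases of $P$'s game.

It privately generates the other layers and the junctions not touching layer $i$. At each vertex of layer $i$, and in each direction, it embeds the $d_{h-1}$ port numbers uniformly at random into $[d_h]$. The remaining numbers represent the new stubs.

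To follow an old stub of layer $i$, it uses its own Phase 1 view if possible, and otherwise spends a Phase 2 probe. This also tells it whether the stub dangles in the copy and therefore belongs to a level-$h$ junction.

The two level-$h$ junctions touching layer $i$ are exposed on demand. The simulation needs a random element of layer $i$ in two situations, which we call *requests*.

* *A seed of $P$ falls in layer $i$.* Then $P_i$ uses its next unused seed.
* *A probe enters layer $i$ from an adjacent layer.* Then $P_i$ takes its next unused seed and a uniform port in the required direction. It accepts if that stub belongs to the junction and is still unexposed, and otherwise tries again. The test needs no probe, since $r_{h-1}\ge1$.

Unused seeds are independent of the graph and of the answers given to $P$. Thus an accepted stub is uniform among the unexposed stubs on its side of the junction. With unlimited seeds and probes, the simulation is therefore exact.

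The actual player $P_i$ stops if it would exceed $s_{h-1}$ seeds or $T_{h-1}$ probes. We couple it with the real game until it stops.

**Claim 1.** $P_i$ runs out of seeds with probability $e^{-\Omega(b)}$.

*Proof.* Each arc stays within a layer or joins adjacent layers. So only seeds of $P$ within $r_h$ layers of $i$ can cause Phase 1 requests.

By (2), each layer contains at most a $1/k$ fraction of the vertices. We have $r_h=O(\log b)$ and $s_h/k\ge b$. Hence there are at most $bs_h/k$ such seeds, except with probability $e^{-\Omega(b)}$.

By (1), each of these seeds causes at most $b$ requests. The total number of requests is then at most
$$b^2s_h/k+T\le2s_{h-1}/b.$$
By (2) and (3), each trial is accepted with conditional probability at least 1/4. A Chernoff bound finishes the proof. ∎

**Claim 2.** Unless it runs out of seeds, $P_i$ simulates the game through every calm time.

*Proof.* Fix a calm time. Call a vertex *deep* if it was discovered by the last probe of an inner chain.

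Let $v$ be a seen vertex of layer $i$ that is not deep. Trace its discovery backwards for as long as the arcs are inner. This uses at most $\ell-1$ arcs from Phase 2 and at most $r_h$ from Phase 1. It ends at a vertex supplied by a request, which is a seed of $P_i$.

Thus $v$ is at inner distance less than $r_h+\ell=r_{h-1}$ from a seed of $P_i$. All its old stubs were examined in Phase 1 of $P_i$'s game. So $P_i$ spends probes only at deep vertices.

A maximal family of disjoint inner chains has at most $u-1$ members, and every inner chain shares a probe with one of them. Every deep vertex is therefore within inner distance ℓ of one of at most $(u-1)\ell$ vertices. Since $\ell\le r_{h-1}$, inequality (1) bounds the number of old stubs at deep vertices by
$$(u-1)\,\ell\,(2d_{h-1})^{\ell+2}\le(u-1)b\le T_{h-1}.\qquad∎$$

During the simulation, every vertex of layer $i$ seen by $P$ is also seen by $P_i$. Apply part (a) of the induction hypothesis to each of the $k$ players $P_i$. With (3) and the two claims, this gives:
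$$\text{except with probability }O(k^hU^{-3})\text{, all junctions are sparse at all calm times.}\tag{4}$$

#### The game stays calm

The next claim is the main point. If there are few collisions, the view has a short description, so it cannot guide $P$ along many inner chains.

**Claim 3.** With probability at least $1-U^{-3}$, no prefix of Phase 2 has both fewer than $t$ collisions and $u$ disjoint inner chains.

*Proof.* Generate the port numbers of a vertex when it is discovered. For Phase 2, draw independent uniform numbers $a_1,\dots,a_T\in[d_h]$ in advance. If probe $j$ is fresh, give the arrival stub the number $a_j$, and number the other stubs uniformly. This produces the correct distribution.

Condition on $a_1,\dots,a_T$ and on everything exposed in Phase 1, including the true identities of the vertices seen there.

*Counting views.* We show that at most $U^{5t}$ view prefixes with fewer than $t$ collisions are possible.

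Given an execution that produces such a prefix, choose $z\in[k]$ so that at most $T/k\le t$ fresh probes discover a vertex in layer $z$ or layer $3k+1-z$. Record:

* the length of the prefix, and $z$;
* the indices of these fresh probes, each with the layer it reaches;
* the indices of the collisions, each with its answer.

There are at most $U^2\cdot U^t\cdot U^{2t}\le U^{5t}$ records.

A record determines the prefix. Call the layers numbered at most $z$ or at least $3k+1-z$ the *margin*. All of them are plain. Replay $P$, keeping track of whether each seen vertex is in the margin and, if so, of its layer. This is known for the Phase 1 vertices.

This information determines whether a probed port dangles. The record identifies each collision and gives its answer. Every other probe $j$ is fresh, and its answer is the next unused name with port number $a_j$.

It remains to update the tracked information after a fresh probe. From the margin, the probe changes the layer by exactly $+1$ or $-1$, according to its direction. From outside, it enters the margin only in layer $z$ or $3k+1-z$, and then it appears in the record. This proves the count.

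*Union bound.* Fix a possible prefix and $u$ disjoint chains in it. A chain is determined by its last probe, so there are at most $U^u$ choices of chains.

This choice specifies $u(\ell-1)$ pairs $(j,\pi)$ with distinct $j$. Each pair says that a chain continues through port π of the vertex discovered by probe $j$.

For this fixed list, consider the following event: for every listed pair, probe $j$ is fresh, π is not its arrival port, and port π of the discovered vertex is old. The event holds whenever this prefix occurs and the chosen chains are inner.

Expose the game in time order, without conditioning on the prefix. When the ports of the vertex discovered at time $j$ are numbered, a specified non-arrival port is old with conditional probability at most
$$\frac{d_{h-1}}{d_h-1}\le d_h^{-1/2}.$$
The event therefore has probability at most $d_h^{-u(\ell-1)/2}\le b^{-Au}=U^{-(5c+4)u}$.

Since $t\le cu$, summing over all choices gives at most $U^{5t+u-(5c+4)u}\le U^{-3}$. ∎

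We now bound collisions. Given everything exposed so far, the partner of a probed stub is uniform among the unexposed stubs on the other side of its junction. If the junction is sparse, a collision has conditional probability at most $1/k$. So the probability of at least $t$ collisions at probes made in sparse junctions is at most
$$\binom Tt k^{-t}\le\left(\frac{eT}{tk}\right)^t\le U^{-3}.\tag{5}$$
For $h=1$, the last step uses $T/k=b^{-3}$ and $t=c$. For $h\ge2$, it uses $T/(tk)=1/b$ and $t\ge b$.

Suppose none of the exceptional events in (4), (5) and Claim 3 occurs. If $j$ were the first non-calm time, all junctions would be sparse before each of the first $j$ probes. That prefix would have fewer than $t$ collisions and $u$ disjoint inner chains, contradicting Claim 3.

Hence the whole game is calm, except with probability $O(k^hU^{-3})$. Together with (4), this proves (a).

For (b), let layer $i$ contain the differing block. The player $P_i$ is the same for σ and σ′. Under either vector, Claims 1 and 2 show that it completes the simulation except with probability $O(k^hU^{-3})$. The simulated view of $P$ is a function of the view of $P_i$. Part (b) of the induction hypothesis completes the proof of Proposition 6. ∎

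## 4. Proof of Theorem 1

Change the $k^{H+3}$ block bits one at a time. By Proposition 6, the views of any player on $G_H^{\mathbf0}$ and $G_H^{\mathbf1}$ have total variation distance $O(k^{2H+3}U^{-3})=o(1)$.

**Reducing the degree.** Replace each vertex by a directed path with one vertex per port, listing the in-ports first. Each original arc now joins the vertices of its two ports. The resulting digraph $G'$ is simple, has $n'=2d_Hn_H$ vertices, and has in- and out-degrees at most 2. It is acyclic if $G_H$ is.

Moreover, $\mathrm{fas}(G')\ge\mathrm{fas}(G_H)/d_H$. Indeed, take a feedback arc set of $G'$ and replace each path arc in it by all out-arcs of the corresponding original vertex. The result is a feedback arc set of $G_H$.

**Simulating an algorithm.** Label $G'$ uniformly at random. A player can answer each neighbourhood query with at most one probe, assigning random unused labels to neighbours as they appear.

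If the algorithm queries an unassigned label, the player needs a uniform unlabelled vertex of $G'$. It takes unused seeds with uniform ports until it finds one. During $T_H$ queries, at most $4T_H=o(n')$ vertices are labelled. So the $s_H=\lambda^2T_H$ seeds suffice with probability $1-o(1)$.

It follows that $T_H$ neighbourhood queries give advantage $o(1)$.

**All sizes.** We have $n'=\Theta(k^{H+7}b\log b)$. For every large $n$, we can therefore choose $b$ with $\Omega(n)\le n'\le n$ and pad with isolated vertices. Since $n=O(U)$,
$$T_H=U^{(H-3)/(H+9)}\ge n^{1-\delta}.$$

Let $\mathcal Y$ be the distribution obtained from $G_H^{\mathbf0}$. Let $\mathcal N$ be the one obtained from $G_H^{\mathbf1}$, conditioned on the event in Lemma 5. The conditioning changes probabilities by $o(1)$. ∎

## 5. Proof of Theorem 2

Let $\Gamma(v)$ be the set of in- and out-neighbours of $v$ in $G$. We call the vertices of the blow-up *names*.

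Each non-edge answer constrains the hidden types. We keep all these constraints and sample exactly from the conditional distribution.

### 5.1 Constraint systems

A *system* $S$ consists of a set $W$ of *free* names, a graph $F$ on $W$, and a set $Z_x\subseteq[n]$ for each $x\in W$. Let $\mu_S$ be the uniform distribution on assignments $\tau\in[n]^W$ satisfying
$$\tau_x\notin Z_x\quad(x\in W),\qquad\qquad \tau_y\notin\Gamma(\tau_x)\quad(xy\in F).$$

The *load* of $x$ is $|Z_x|+\Delta\deg_F(x)$. Put $\theta=1/30$. The system is *light* if all loads are at most $\theta n$. A light system has a valid assignment, by greedy choice.

To *pin* $x$ to $v$, remove $x$ and add $\Gamma(v)$ to $Z_y$ for each $F$-neighbour $y$ of $x$. This increases no load. If $\mu_S(\tau_x=v)>0$, the new system describes the conditional law given $\tau_x=v$.

A *$p$-coin* is a procedure that returns heads with probability exactly $p$. Every call uses fresh randomness.

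**Lemma 7.** For every light system $S$, every $x\in W$ and every $v\in[n]$, there is an $\frac n2\mu_S(\tau_x=v)$-coin, denoted $\mathsf{Coin}(S,x,v)$, that makes at most 4 neighbourhood queries in expectation.

*Proof.* We use induction on $|W|$. Let $z_1,\dots,z_m$ be the $F$-neighbours of $x$, so that $m\Delta\le\theta n$.

For $w\in[n]$, let $S_i^w$ be obtained from $S$ by deleting $x$ and adding $\Gamma(w)$ to $Z_{z_1},\dots,Z_{z_{i-1}}$. This system is light and has fewer names. Put
$$p_i(w)=\mu_{S_i^w}\big(\tau_{z_i}\in\Gamma(w)\big),\qquad \beta(w)=1-\prod_{i\le m}(1-p_i(w))=\sum_{i\le m}p_i(w)\prod_{j<i}(1-p_j(w)).$$
By the chain rule, $1-\beta(w)$ is the probability, in the system with $x$ deleted, that no $z_i$ has its type in $\Gamma(w)$. Define
$$a(w)=\mathbf 1[w\notin Z_x]\,(1-\beta(w)),\qquad \gamma=1-\frac1n\sum_wa(w)=\frac{|Z_x|}n+\frac1n\sum_{w\notin Z_x}\beta(w).$$
The marginal of $\tau_x$ is proportional to $a$. Hence
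$$\frac n2\,\mu_S(\tau_x=v)=\frac{a(v)}{2(1-\gamma)}=a(v)\sum_{j\ge0}2^{-j-1}(2\gamma)^j.\tag{6}$$

We build four coins. The first three need one direct query, to learn $\Gamma(w)$.

1. *A $p_i(w)$-coin.* Select at most one $y\in\Gamma(w)$, each with probability $2/n$. Return $\mathsf{Coin}(S_i^w,z_i,y)$, or tails if nothing is selected. The expected number of recursive calls is at most $2\Delta/n$.

2. *An $a(w)$-coin.* Return heads if $w\notin Z_x$ and the $p_i(w)$-coins for $i=1,\dots,m$ all show tails. The expected number of recursive calls is at most $2\theta$.

3. *A $4\beta(w)$-coin.* Select at most one pair $(i,y)\in[m]\times\Gamma(w)$, each with probability $8/n$. This is possible because $8\theta<1$. Return heads if a pair is selected, $\mathsf{Coin}(S_i^w,z_i,y)$ shows heads, and the $p_j(w)$-coins for $j<i$ all show tails. The expected number of recursive calls is at most $8\theta(1+2\theta)\le9\theta$.

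4. *A $2\gamma$-coin.* With probability $2|Z_x|/n$, return heads. On a disjoint event of probability 1/2, choose $w$ uniformly, and return heads if $w\notin Z_x$ and a $4\beta(w)$-coin shows heads. In all other cases return tails.

Now draw $J\ge0$ with $\Pr[J=j]=2^{-j-1}$. Return heads if one $a(v)$-coin and $J$ independent $2\gamma$-coins all show heads. By (6), the probability of heads is correct.

Since $\mathbb E J=1$, the procedure makes in expectation at most 2 direct queries and at most $11\theta<1/2$ recursive calls. By induction, its expected cost is at most $2+\frac12\cdot4=4$. When $|W|=1$, there are no recursive calls. ∎

We can also sample $\tau_x$ exactly at $O(1)$ expected cost. Choose $v$ uniformly, accept it if $\mathsf{Coin}(S,x,v)$ shows heads, and otherwise repeat. Each trial succeeds with probability 1/2.

### 5.2 The simulator

First consider a reference process that knows the true types. It maintains a system $S$ and the types of the pinned names. Initially all names are free and there are no constraints. On a query $\{x,y\}$ it does the following.

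1. It reveals and pins any free endpoint that has already occurred in $\lfloor\theta n/\Delta\rfloor$ queries.
2. If $x$ and $y$ are adjacent, it reveals and pins both.
3. Otherwise it records the non-edge. If both names are free, it adds $xy$ to $F$. If one is pinned to $v$ and the other is free, it adds $\Gamma(v)$ to the forbidden set of the free name.

Given the history of this process, the free types have law $\mu_S$. A query adds at most Δ to the load of each endpoint, so Step 1 keeps $S$ light.

It suffices to reproduce the transition probabilities of this process. Whenever the simulator pins a name to $v$, it queries $v$ and stores the answer.

Step 1 uses the exact sampler. It pins at most $2\Delta Q/(\theta n)$ names in total. For Steps 2 and 3 there are three cases.

*Both names are pinned.* The answer is already known.

*The name $x$ is pinned to $v$, and $y$ is free.* Select at most one $w\in\Gamma(v)$, each with probability $2/n$. If one is selected and $\mathsf{Coin}(S,y,w)$ shows heads, pin $y$ to $w$ and report the corresponding arcs. This outcome has probability $\mu_S(\tau_y=w)$. Otherwise record a non-edge.

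*Both names are free.* Declare the pair a **pseudo edge** with probability $4\Delta/n$. For a pseudo edge, choose $v\in[n]$ and $i\in[\Delta]$ uniformly. If $v$ has an $i$-th neighbour $w$, flip $\mathsf{Coin}(S,x,v)$. On heads, flip $\mathsf{Coin}(S',y,w)$, where $S'$ is $S$ with $x$ pinned to $v$.

If both coins show heads, pin $x$ to $v$ and $y$ to $w$, and report the corresponding arcs. In all other cases record a non-edge in $S$. Each ordered adjacent pair $(v,w)$ is produced with probability
$$\frac{4\Delta}n\cdot\frac1{n\Delta}\cdot\frac n2\,\mu_S(\tau_x=v)\cdot\frac n2\,\mu_{S'}(\tau_y=w)=\mu_S(\tau_x=v,\ \tau_y=w).$$

In each case, every adjacent outcome has the correct probability, and hence so does the non-edge outcome. The simulation is therefore exact. Steps 2 and 3 cost $O(\Delta/n)$ expected neighbourhood queries per pair query. The total expected cost is $O(\Delta Q/n)$. ∎

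## 6. Proof of Theorem 3

Blow-ups preserve acyclicity and 3-colourability. They also preserve distance from these properties, as follows.

Suppose $G$ needs at least $\varepsilon_0n$ deletions to acquire the property. Take $M\ge n^2$. With probability $1-o(1)$, every type has at least $M/(2n)$ names.

Let $D$ be a set of deletions that gives $B_M(G)$ the property; insertions never help. Choose one uniform name of each type. These names induce a copy of $G$, which contains each element of $D$ with probability at most $4n^2/M^2$. Therefore
$$|D|\ge\frac{\varepsilon_0}{4n}M^2.\tag{7}$$

Given a small ε, set $n=\lfloor\varepsilon_0/(4\varepsilon)\rfloor$. Apply Theorem 2 to a $Q$-query ε-tester, and stop the simulation at 20 times the bound on its expected cost. By Markov's inequality, this changes each acceptance probability by at most 1/20.

We obtain an algorithm with $O(\Delta Q/n)$ neighbourhood queries. For large $n$, it accepts graphs with the property with probability at least 0.6. It accepts graphs needing $\varepsilon_0 n$ deletions with probability at most 0.4.

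**(a)** Theorem 1 gives $Q/n=\Omega(n^{1-\delta})$. Hence $Q=\Omega_\delta(\varepsilon^{-2+\delta})$.

**(b)** Bogdanov, Obata and Trevisan [BOT02] proved the following for some constants Δ and $\varepsilon_0>0$. Among $n$-vertex graphs of maximum degree Δ, distinguishing the 3-colourable ones from those needing $\varepsilon_0n$ edge deletions requires $\Omega(n)$ queries. So for κ = 3 we get $Q=\Omega(n^2)=\Omega(\varepsilon^{-2})$.

For κ > 3, add κ − 3 independent sets of $M$ new vertices to $B_M(G)$, and join each new set to every vertex outside it. Queries involving new vertices have known answers. The new graph is κ-colourable if $G$ is 3-colourable.

Conversely, suppose that deleting $D$ makes the new graph κ-colourable. Choose one uniform name of each type and one uniform vertex from each new set. For each edge of $D$ between chosen vertices, make deletions in the chosen copy of $G$ as follows.

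| Edge of $D$ | Probability that both ends are chosen | Deletions in $G$ |
|---|---|---|
| between two names | at most $4n^2/M^2$ | that edge |
| between a name and a new vertex | at most $2n/M^2$ | the at most Δ edges at that name |
| between two new vertices | $1/M^2$ | all edges, at most $\Delta n$ |

If any edge of $G$ survives, then after the deletion of $D$ the chosen new vertices still form a clique, joined to every endpoint of a surviving edge. Only three colours remain for those endpoints, so what is left of $G$ is 3-colourable.

For $n\ge\Delta$, the expected number of deletions is at most $4n^2|D|/M^2$. Thus (7) still holds. The new graph has at most $\kappa M$ vertices, so the same simulation with $n=\lfloor\varepsilon_0/(4\kappa^2\varepsilon)\rfloor$ gives $Q=\Omega_\kappa(\varepsilon^{-2})$. ∎
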